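\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\intr}{\operatorname{int}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Homogeneous bounded domains in Hilbert space}
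\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\sl Let $\Omega$ be a bounded domain in a complex Hilbert space, and suppose that its complete holomorphic vector fields fill out the tangent space at a point. We prove that $\Omega$ is biholomorphic to an affinely homogeneous Siegel domain over a cone of finite rank. This extends the theorem of Vinberg, Gindikin and Piatetski-Shapiro to infinite dimensions. No boundary regularity, convexity, symmetry or separability is assumed. The Bergman metric is replaced by an intrinsic scaling process and by the cone of vector fields whose flows extend to a half-plane.
\end{quote}

\section{Introduction}

The theorem of Wong [WON] and Rosay [ROS] singles out the ball in $\CC^n$ as the only bounded domain with an automorphism orbit that accumulates at a strongly pseudoconvex boundary point. Kim and Krantz [KIK] carried it over to bounded convex domains in a separable Hilbert space. Byun, Gaussier and Kim [BGK] then removed boundedness, and Kim and Ma [KM] removed convexity.

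These results recognize one domain, and they need a smooth piece of boundary. Behind them lies a broader question: which domains in Hilbert space have many automorphisms? The basic case is that of a transitive group.

In $\CC^n$ this problem goes back to \'E.~Cartan [CAR], who classified the symmetric domains. Piatetski-Shapiro found homogeneous domains that are not symmetric (see [PS]). In 1963 Vinberg, Gindikin and Piatetski-Shapiro [VGP] proved that every homogeneous bounded domain is an affinely homogeneous Siegel domain. Nakajima [NAK] extended this to hyperbolic manifolds.

In infinite dimensions the symmetric case is well understood, through the work of Vigu\'e [VIG], Kaup and Upmeier [KU], and Kaup [KAU]. More recently Chu [CHU] characterized the symmetric tube domains by the geometry of their cones, and Chu, Kim and Kim [CKK] determined which symmetric domains are uniformly squeezing with respect to a Hilbert ball. This theory rests on the Jordan structure that a symmetry provides. We know of no earlier structure theorem for general homogeneous bounded domains in Hilbert space.

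The present paper proves the theorem of [VGP] in Hilbert space, with homogeneity understood in the sense of Banach Lie groups.

Several tools are borrowed. Invariant cones in Lie algebras are classical [VIN], and ultrapowers were applied to complete vector fields by Dineen [DIN]. Sandwich elements are due to Kostrikin [KOS]. Their relation to $\mathfrak{sl}_2$-triples is familiar from the theory of extremal elements [CSUW]. The grading that we construct is the one found on Siegel domains by Kaup, Matsushima and Ochiai [KMO]. Our scaling process selects its points as in the lemmas of Brody and Zalcman.

\section{Preliminaries}

\subsection{Homogeneous domains and Siegel domains}

We use the bracket $[Y,Z]=DY\cdot Z-DZ\cdot Y$, so that $(\exp Y)_*=e^{\ad Y}$. If $Y(o)=0$, then $[Y,Z](o)=DY(o)Z(o)$. We call $Y$ \emph{nilpotent} if $\ad Y$ is nilpotent on the Lie algebra under discussion.

Let $\Omega$ be a bounded domain in a complex Hilbert space $\cH\ne0$. By a theorem of Upmeier and Vigu\'e ([UPM], [VIG]), its complete holomorphic vector fields form a real Banach Lie algebra $\mathfrak{aut}(\Omega)$. The norm may be taken to be the supremum over any ball at positive distance from $\partial\Omega$, and all these norms are equivalent.

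We call $\Omega$ \emph{Lie homogeneous} if $\{Y(o):Y\in\mathfrak{aut}(\Omega)\}=\cH$ for some $o\in\Omega$. Equivalently, a Banach Lie group acts transitively by automorphisms, with orbit maps having surjective differentials. In $\CC^n$ this is ordinary homogeneity. Every bounded symmetric domain is Lie homogeneous [VIG].

Let $V$ be a real Hilbert space. Let $C\subset V$ be a closed convex cone with interior and with a bounded base; the latter means that some $\varphi\in V^*$ satisfies $\varphi(v)\ge\|v\|$ on $C$. Let $U$ be a complex Hilbert space. Let $\Phi:U\times U\to V_\CC$ be a bounded Hermitian map with $\Phi(u,u)\in C$ and $\|\Phi(u,u)\|\ge c\|u\|^2$ for some $c>0$. The associated \emph{Siegel domain} is
$$
\cD(C,\Phi)=\{(u,w)\in U\times V_\CC:\ \Im w-\Phi(u,u)\in\intr C\}.
$$
It is \emph{affinely homogeneous} if its complete affine vector fields fill out the tangent space at a point. The cone has \emph{finite rank} if its chains of faces have bounded length.

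\subsection{Models and their ultrapowers}

We need a class of spaces that is closed under scaling limits.

\begin{definition}
A \emph{model} consists of a connected complex Hilbert manifold $M$, a point $o\in M$, a map $F$ and a Lie algebra $\fg$ such that:
\begin{itemize}
\item[(i)] $F$ is a bounded holomorphic map of $M$ into a Hilbert space. It sends a neighborhood of $o$ biholomorphically onto the ball of radius $2$, with $F(o)=0$.
\item[(ii)] $\fg$ is a real Banach Lie algebra of complete holomorphic vector fields on $M$. For each $r\le1$ its norm is equivalent to the supremum norm over the ball of radius $r$ in this chart.
\item[(iii)] $\fg(o)=T_oM$.
\end{itemize}
A constant is \emph{universal} if it depends only on the bounds implicit in (i)--(iii).
\end{definition}

A Lie homogeneous bounded domain is a model. Let $G$ be the group generated by the flows of $\fg$. Let $|\cdot|$ be the Carath\'eodory norm on tangent vectors, and $d$ its integrated distance. Near $o$ this norm is comparable to the chart norm. By (iii), the orbit $Go$ contains a $d$-ball about $o$. Since $G$ acts by isometries, it is transitive and $d$ is complete.

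Let $\|Y\|_z$ be the supremum of $|Y|$ on the $d$-ball of a small fixed radius about $z$. Then $\|g_*Y\|_{gz}=\|Y\|_z$ for $g\in G$, and $\|\cdot\|_o$ is equivalent to the norm of $\fg$. We can move $z$ to $w$ by $O(1+d(z,w))$ exponentials of bounded fields. Hence
\begin{equation}\label{crude}
\|Y\|_w\lesssim e^{Kd(z,w)}\|Y\|_z
\end{equation}
with $K$ universal. If $Z\in\fg_\CC$ and $\|Z\|_z$ is small, then $\exp Z$ is defined near $z$. Thus \emph{a trajectory of $Z$ of finite length can always be continued.}

Take a sequence of models with the same bounds, and a free ultrafilter. The sequences $(z_n)$ with $d(o,z_n)$ bounded, modulo those at limiting distance zero, form a Hilbert manifold. Its charts are the limits of the maps $F\circ g_n^{-1}$. With the Banach ultraproduct of the Lie algebras, it is again a model with the same bounds. For a constant sequence we obtain an \emph{ultrapower} $(\wh M,\wh\fg)$, and hats will always denote ultrapowers. A proof \emph{by compactness} means that counterexamples with worse and worse constants would give an impossible configuration in an ultraproduct.

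The real parts of the spectrum of a bounded operator $A$ are called its \emph{weights}. We use the following standard facts.
\begin{itemize}
\item $A$ has the same spectrum on an ultrapower. Boundary points of the spectrum are eigenvalues there, both for $A$ and for its adjoint.
\item If the spectrum lies in disjoint vertical strips, then the space splits accordingly. The summands are recognized by the growth of $e^{\theta A}$ as $\theta\to\pm\infty$.
\item A bounded map that intertwines two operators with disjoint spectra is zero.
\end{itemize}

\subsection{Basic estimates}

We use the classical cross theorem of Bernstein and Siciak [JP] in the following form. For $j=1,2$, let $S_j$ be a horizontal strip containing $A_j=\RR$, or a disc containing a closed disc $A_j$. Let $h_j$ be the harmonic measure that is $0$ on $A_j$ and $1$ on $\partial S_j$. Then a separately holomorphic function on $(A_1\times S_2)\cup(S_1\times A_2)$ that is bounded by $1$ extends holomorphically, with the same bound, to $\{h_1+h_2<1\}$.

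\begin{lemma}\label{basic}
The following hold in every model.
\begin{itemize}
\item[(a)] If $Y,Y'\in\fg$ commute and $Y'(z)=iY(z)$, then $Y(z)=0$.
\item[(b)] If $(\ad Y)^n=0$, then $\|Y\|_z\le K_n|Y(z)|$, with $K_n$ universal.
\item[(c)] If $\phi$ maps the unit disc holomorphically into $M$, then
$$|Y(\phi(\zeta))|\lesssim\|Y\|_{\phi(0)}/(1-|\zeta|),$$
with a universal constant.
\item[(d)] If $\gamma$ is an automorphism and $d(z,\gamma z)$ is bounded, then $f\circ\gamma=f$ for every bounded holomorphic function $f$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The map $s+it\mapsto\exp(sY+tY')z$ is entire. It is constant by Liouville's theorem.

(b) By compactness it suffices to show that $Y(o)=0$ forces $Y=0$. The group $e^{t\ad Y}$ is then polynomial and isometric, so $\ad Y=0$. Hence $DY(o)=0$, and Cartan's uniqueness theorem gives $Y=0$.

(c) Let $\|Y\|_{\phi(0)}=1$, and let $f$ be holomorphic with $|f|\le1$. For a universal $c>0$, the function $f(\exp(tY)\phi(\zeta))$ is defined on $\RR\times\{|\zeta|<1\}$ and on $\{|\Im t|<c\}\times\{|\zeta|\le c\}$. By the cross theorem it extends to $|\Im t|<c'(1-|\zeta|)$. Apply Cauchy's estimate in $t$.

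(d) Put $\Psi=(f\circ\gamma-f,\ \epsilon f):M\to\CC^2$. Choose $z_n=g_no$ with $\|\Psi(z_n)\|\to\sup\|\Psi\|$. The limit of $\Psi\circ g_n$ on $\wh M$ attains its maximum norm, so it is constant. Hence $f(\gamma z_n)-f(z_n)\to0$ along the ultrafilter. This gives $\sup\|\Psi\|\le\epsilon\sup|f|$. Let $\epsilon\to0$.
\end{proof}

\section{Main Theorem}

\begin{theorem}\label{main}
Every Lie homogeneous bounded domain in a complex Hilbert space is biholomorphic to an affinely homogeneous Siegel domain $\cD(C,\Phi)$, and the cone $C$ has finite rank. Conversely, every affinely homogeneous Siegel domain is biholomorphic to a Lie homogeneous bounded domain in a Hilbert space.
\end{theorem}

One consequence is a characterization of the ball that makes no reference to the boundary.

\begin{corollary}\label{ball}
A Lie homogeneous bounded domain in a Hilbert space is biholomorphic to a convex domain, and so is contractible. It is biholomorphic to a Hilbert ball if and only if its Carath\'eodory norm is strictly convex at one point.
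\end{corollary}

The classical proof starts from the Bergman metric, and then uses traces, compact isotropy groups and triangular subgroups. None of these is available here. We do not even know in advance that the isotropy group preserves an inner product.

We look instead for the real translations $w\mapsto w+v$, $v\in C$, of the future Siegel domain. Their flows extend to the upper half-plane, and this is an intrinsic property. Section 4 studies such vector fields, and Section 5 produces them by scaling. A minimal one either lies in an abelian ideal or belongs to an $\mathfrak{sl}_2$-triple. Section 6 treats the ideal. Section 7 combines the two cases into a grading of an ultrapower of $\fg$. In Section 8 this grading descends to $\fg$ and yields the Siegel coordinates.

\section{Positive Vector Fields}

\subsection{The positive cone}

We call $X\in\fg$ \emph{positive} if $\exp(tX)$ is defined on all of $M$ for $\Im t\ge0$. Let $W$ be the set of positive fields, and write $Y\le X$ when $X-Y\in W$.

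\begin{lemma}\label{cone}
The set $W$ is a closed convex $G$-invariant cone with $W\cap(-W)=0$. If $0\le Y\le X$, then $\|Y\|_z\lesssim\|X\|_z$, with a universal constant. Ultralimits of positive fields are positive, and an element of $\fg$ that is positive on $\wh M$ is positive on $M$.
\end{lemma}

\begin{proof}
If $X$ is positive, then the forward flow of $iX$ does not increase $|\cdot|$. Conversely, if the local forward flow has this property, then the speed along each trajectory is non-increasing, so $X$ is positive. By Trotter's product formula the property passes to sums. The bound on the speed gives both statements about ultrapowers, and these imply that $W$ is closed. Liouville's theorem gives $W\cap(-W)=0$. The norm inequality follows by compactness.
\end{proof}

In particular, a nonconstant polynomial $\RR\to W$ has even degree and a positive leading coefficient. A polynomial with values in an order interval is constant. Also, if $X\in W$ and $X(o)=0$, then the eigenvalues of $DX(o)$ lie in $i[0,\infty)$.

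\begin{lemma}\label{halfplane}
{\rm(a)} If $X$ is nilpotent and one trajectory of $iX$ exists for all positive times, then $X$ is positive.

{\rm(b)} Suppose that $d(o,z_s)\le\log s+O(1)$ and $\|Y\|_{z_s}=O(s^{-1/2})$ as $s\to\infty$. Then $(\ad Y)^{n_0}=0$, with $n_0$ universal.
\end{lemma}

\begin{proof}
(a) Let the trajectory start at $z$, and write $\tau_t=\exp(tX)$ and $N=\ad X$. The orbit $\tau_tz$ is defined on a half-plane $\Im t>-c$. So $d(z,\tau_tz)=O(\log(2+|t|))$ for $\Im t\ge0$, and $\tau_t$ is defined as a germ at $z$. Let $|f|\le1$ and $Y_1,\dots,Y_k\in\fg$. By \eqref{crude} and Cauchy's estimates,
$$
Y_1\cdots Y_k(f\circ\tau_t)(z)=\bigl((e^{tN}Y_1)\cdots(e^{tN}Y_k)f\bigr)(\tau_tz)
$$
has polynomial growth on $\Im t\ge0$. So does every Taylor coefficient of $f\circ\tau_t$ at $z$.

For real $t$ these coefficients obey Cauchy's estimates. By the Phragm\'en--Lindel\"of theorem they obey the same estimates on the half-plane. Hence, for $w$ in a ball of universal radius about $z$, the function $t\mapsto f(\tau_tw)$ extends to $\Im t>0$ with bound $2$. The trajectory $\tau_{is}w$ therefore has speed $O(1/s)$ and never stops. A chain of such balls reaches every point of $M$.

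(b) For complex $|t|\le s^{1/2}$, the operator $e^{t\ad Y}$ is bounded for $\|\cdot\|_{z_s}$. By \eqref{crude} it is $O(s^{2K})$ for $\|\cdot\|_o$. So it is a polynomial in $t$ of degree at most $4K$.
\end{proof}

\subsection{Translations and their order ideals}

A \emph{translation} is a nonzero nilpotent positive field $X$. Put $z_s=\exp(isX)o$. The Schwarz lemma gives $|X(z_s)|\le1/(2s)$. By Lemmas \ref{basic}(b) and \ref{halfplane}(b), $(\ad X)^{n_0}=0$ and $\|X\|_{z_s}\lesssim1/s$. For nilpotent $Y$, parts (b) and (c) of Lemma \ref{basic} give the Harnack inequality
\begin{equation}\label{harnack}
\|Y\|_{z_s}\lesssim\max(s/s',s'/s)\,\|Y\|_{z_{s'}}\qquad(s,s'\ge1).
\end{equation}
The constant depends on the order of nilpotency. Define
$$
\|v\|_X=\inf\{c:-cX\le v\le cX\},\qquad V_X=\{v\in\fg:\|v\|_X<\infty\}.
$$
By Lemma \ref{cone}, $V_X$ is a Banach space in this norm. We do not yet know that it is closed in $\fg$.

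\begin{lemma}\label{ideal}
Let $X$ be a translation and $N=\ad X$.
\begin{itemize}
\item[(a)] $V_X$ is abelian. It consists of those $v$ with $Nv=0$ and $\|v\|_{z_s}=O(1/s)$. With universal constants,
$$\sup_{s\ge1}s\|v\|_{z_s}\lesssim\|v\|_X\lesssim\liminf_{s\to\infty}s\|v\|_{z_s}.$$
\item[(b)] The norm $\|\cdot\|_X$ is equivalent to a Hilbert norm, with universal constants.
\item[(c)] If $Y$ is nilpotent, then $N^3Y=0$ and $N^2Y\in V_X$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $v\in V_X$. The polynomial $e^{tN}v$ stays in an order interval, so $Nv=0$. Lemma \ref{cone} gives the first inequality, and then $(\ad v)^{n_0}=0$. If $v\ge0$, then $X+v$ is a translation with the same order ideal, so $v$ commutes with $V_X$. Thus $V_X$ is abelian.

Conversely, let $Nv=0$ and $\|v\|_{z_s}=O(1/s)$. Then $(\ad v)^{n_0}=0$. Suppose that the lower limit in (a) is smaller than a suitable universal constant. By \eqref{harnack}, $s\|v\|_{z_s}$ is then small for all $s\ge1$. So $\exp(\pm isv)z_{1+s}$ is defined for all $s\ge0$, and it is a trajectory of $i(X\pm v)$. Lemma \ref{halfplane}(a) gives $X\pm v\ge0$.

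(b) Measure $s\,v(z_s)$ in a chart $F\circ g^{-1}$ centered at $z_s$, and take an ultralimit as $s\to\infty$.

(c) Let $k$ be the largest integer with $v=N^kY\ne0$, and suppose that $k\ge2$. Then $Nv=0$, and $\|v\|_{z_s}\lesssim s^{-k}\|Y\|_{z_s}=O(s^{1-k})$ by \eqref{harnack}. By (a), $v\in V_X$ and $k=2$.
\end{proof}

\begin{lemma}[Finite rank]\label{rank}
There is a universal $r_0$ with the following properties.
\begin{itemize}
\item[(a)] If $Y_1,\dots,Y_r\ge0$, their sum $S$ is a translation, and $\|Y_j\|_S\ge1/2$ for all $j$, then $r\le r_0$.
\item[(b)] Every chain $V_{X_1}\subsetneq\dots\subsetneq V_{X_r}$ has $r\le r_0$.
\item[(c)] For each translation $X$, the cone $W\cap V_X$ has a bounded base in $V_X$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) All signed sums of the $Y_j$ have norm at most $1$ in $V_S$. Apply the parallelogram law.

(b) We have $X_j\notin V_{X_{j-1}}$, and $W$ is closed. So if $Y_j=\epsilon_jX_j$ and the $\epsilon_j$ decrease fast enough, then $\sum_iY_i-2Y_j\notin W$ for every $j$. Apply (a).

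(c) Every functional on $V_X$ is a difference of positive ones. So if (c) fails, then $0$ is in the weak closure of the positive unit vectors. Given $r$, choose inductively positive unit vectors $u_j$ and positive functionals $\varphi_j$ with
$$\varphi_j(X)=\varphi_j(u_j)=1,\qquad \varphi_j(u_k)\le4^{-2r}\quad(j<k\le r).$$
For $Y_j=4^ju_j$ and $S=\sum Y_j$ we get $\varphi_j(S)\le2\varphi_j(Y_j)$. This contradicts (a) when $r>r_0$.
\end{proof}

A translation $X$ is \emph{minimal} if $V_X=\RR X$. If $\dim V_X\ge2$, then a nonzero boundary point of $W\cap V_X$ has a smaller order ideal. By (b), every $V_X$ therefore contains a minimal translation.

\subsection{Sandwiches and triples}

A \emph{sandwich} is an element with $(\ad X)^2=0$. A \emph{triple} will mean a subalgebra $\fs\cong\mathfrak{sl}_2(\RR)$ with a basis $X,H,X^-$ such that $X,X^-\in W$ and
$$
[H,X]=X,\qquad[H,X^-]=-X^-,\qquad[X^-,X]=2H,
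$$
and such that $\fg$ is the direct sum of $\fs$, of two-dimensional irreducible $\fs$-modules, and of the centralizer of $\fs$. A triple remains a triple in an ultrapower. We put $R=(X+X^-)/2$.

\begin{lemma}\label{dichotomy}
{\rm(a)} Positive sandwiches commute with $W$, and they form a closed convex $G$-invariant cone.

{\rm(b)} A minimal translation $X$ that is not a sandwich belongs to a triple. If $X$ commutes with some mutually commuting triples, then the new triple can be chosen to commute with them.
\end{lemma}

\begin{proof}
(a) If $X$ is a sandwich and $X'\in W$, then $X'+t[X,X']\in W$ for all $t$. So $[X,X']=0$. If $X'$ is also a sandwich, apply this to $e^{t\ad Y}X'$ and differentiate. We get $\ad X\ad X'=0$, so $X+X'$ is a sandwich.

(b) Put $N=\ad X$. Since $N^2\ne0$, some conjugate $X'=e^{t\ad Y}X$ does not commute with $X$. The polynomial $e^{tN}X'$ has even degree, so $N^2X'\ne0$. By Lemma \ref{ideal}(c), $N^2X'$ is a multiple of $X$. Project onto the centralizer $\fc$ of the given triples. This yields $X\in N^2\fc$, hence some $H\in[X,\fc]$ with $[H,X]=X$.

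Morozov's lemma [JAC, III.11] now supplies $X^-\in\fc$. Its proof needs only the nilpotency of $N$, which forces $\ad H$ on $\ker N$ to satisfy a polynomial with nonnegative roots. Since $N$ is nilpotent, $\fg$ is a sum of irreducible $\fs$-modules of bounded dimension. Their lowest vectors of nonzero weight are nilpotent. Lemma \ref{ideal}(c) then shows that the dimensions are at most $3$, and that the only three-dimensional module is $\fs$. Finally, $X^-=e^{\pi\ad R}X$ is positive.
\end{proof}

\section{The Scaling Process}

\subsection{Construction of translations}

We follow a complex orbit to the edge of its strip of definition, and rescale there.

\begin{proposition}\label{scaling}
Let $\fb\subset\fg$ be a closed subalgebra such that $\fb(o)$ is a nonzero complex subspace. Then $\wh\fb$ contains a translation of $\wh M$.
\end{proposition}

\begin{proof}
Take $Y\in\fb$ with $Y(o)\ne0$. Its complex orbit is not entire. After a change of sign, $z(s)=\exp(-isY)o$ has a maximal interval of existence $[0,b)$ with $b<\infty$.

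Let $G_\fb$ be the group generated by the flows of $\fb$. By the closed graph theorem, each $Y_1\in\fb$ has a partner $Y_2\in\fb$ with $Y_2(o)=-iY_1(o)$ and $\|Y_2\|\lesssim\|Y_1\|$. Given $g\in G_\fb$, apply this to $Y_1=g^{-1}_*Y$. Passing from $go$ to $g\exp(hY_2)o$ is an Euler step for $-iY$, with error $O(h^2)$. Hence every $z(s)$ lies in the closure of $G_\fb o$.

Put $\nu(s)=\|Y\|_{z(s)}$. Since the trajectory stops at $b$, we have $\nu(s)\gtrsim1/(b-s)$. So there are $s_n\to b$ with
$$
(b-s)^{1/2}\nu(s)\le2(b-s_n)^{1/2}\nu(s_n)\qquad(0\le s\le s_n).
$$
Choose $g_n\in G_\fb$ with $d(g_no,z(s_n))\to0$. Let $X\in\wh\fb$ be the limit of $X_n=\nu(s_n)^{-1}(g_n^{-1})_*Y$. Then $X\ne0$.

The curve $g_n^{-1}z(s)$, traversed backward from $s_n$, is a trajectory of $iX_n$. Its speed is at most $2$, and its duration $s_n\nu(s_n)$ tends to infinity. So $iX$ has a complete forward trajectory through $o$.

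Fix $\sigma\ge1$, and consider the point of this curve at which $b-s=\sigma(b-s_n)$. By the Schwarz lemma on a strip, it lies within $\log\sigma+O(1)$ of $o$. There $X_n$ has norm at most $2\sigma^{-1/2}$. By Lemma \ref{halfplane}, $X$ is nilpotent and positive.
\end{proof}

\subsection{A maximal model}\label{maximal}

All iterated ultrapowers of a given model have the same $r_0$. Among them, choose one that has a chain $V_{e_1}\subsetneq\dots\subsetneq V_{e_\ell}$ of the greatest possible length, where the $e_j$ are nonzero positive sandwiches. The chain stays strict in further ultrapowers. If $u$ is a positive sandwich in any of them, then $V_{e_\ell+u}=V_{e_\ell}$ by maximality, so $u\in V_{e_\ell}$. If $\ell=0$, there are no nonzero positive sandwiches in any of them.

Next consider mutually commuting triples $\fs_1,\dots,\fs_k$, and put $S=\sum X_j$. The group $e^{\theta\ad H_j}$ scales $X_j$ and fixes the other terms of $S$. It follows that $\|X_j\|_S=1$, so $k\le r_0$. Pass to a further iterated ultrapower in which $k$ is as large as possible.

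\emph{In Sections 6 and 7, $(M,\fg)$ denotes this maximal model.} The constants there may depend on it.

\section{The Ideal of Sandwiches}

Assume that $\ell\ge1$. Put $e_0=e_\ell$ and $V=V_{e_0}$. This space is abelian and $G$-invariant, so its closure $E$ in $\fg$ is an abelian ideal. Thus $C=W\cap V$ is the cone of all positive sandwiches. For every positive sandwich $u$, in $\fg$ or in $\wh\fg$,
\begin{equation}\label{dom}
u\le K\|u\|\,e_0 .
\end{equation}
Otherwise a suitable sum $\sum2^{-n}u_n$ would not lie in the order ideal of $e_0$.

By compactness and Lemma \ref{basic}(a),(b), evaluation at $o$ is bounded below on $E_\CC$. In particular $E$ is reflexive. Put
$$\fl=\{Y\in\fg:Y(o)\in E_\CC(o)\}.$$

\begin{proposition}\label{vertex}
We have $V=E$. There is an $e\in\intr C$ such that $Y(o)-i[Y,e](o)\in V(o)$ for all $Y\in\fl$.
\end{proposition}

The proof occupies the next three subsections.

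\subsection{A convex tube}

Let $D$ be the open set of those $y\in E$ for which $\exp(ity)o$ exists for $0\le t\le1$. Let $y_1,y_2\in D$. Apply the cross theorem to $f(\exp(t_1y_1+t_2y_2)o)$, with two strips $-c<\Im t_j<1+c$. It shows that the trajectory of $i(ay_1+(1-a)y_2)$ has bounded speed up to time $1$ when $0\le a\le1$. So $D$ is convex.

The recession cone of $D$ is $C$, by Lemma \ref{halfplane}(a). The set $D\cap(-D)$ is bounded, by the Schwarz lemma. If the base point is moved to $\exp(iy)o$, then $D$ is replaced by $D-y$. Consequently $y$ stays away from $\partial D$ as long as $\exp(x+iy)o$ stays bounded.

Let $Y\in\fl$, with $Y(o)=(a+ib)(o)$ and $a,b\in E$. Under the map $\zeta\mapsto\exp(\zeta)o$ from $E+iD$ to $M$, the field $Y$ corresponds to $\zeta\mapsto a+ib+[Y,\zeta]$. So $\fl$ is a subalgebra, and $Y$ induces the affine field
$$y\mapsto b+[Y,y],$$
whose flow preserves $D$. We can prescribe the value $b'\in E$ of this field at any $y\in D$. To do so, put $z=\exp(iy)o$ and choose $Y$ with $Y(z)=ib'(z)$ and $\|Y\|_z\lesssim\|b'\|_z$.

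Regard affine fields as operators on $\RR\oplus E$. Let $\fa$ be the norm closure of those induced by $\fl$. The flows of $\wh\fa$ preserve the closed convex set $\wh D\subset\wh E$, the ultrapower of $\overline D$. Let $C'$ be the recession cone of $\wh D$; it contains $C$.

Every $u\in C'$ is a positive sandwich. Indeed, for $s>0$ the element $su$ is represented by vectors $y_n$ with $\frac32y_n\in D$. The trajectories of $iy_n$ then have bounded speed up to time $1$, and Lemma \ref{halfplane}(a) applies to $u$.

\subsection{An approximate dilation}

\begin{lemma}\label{narrow}
There is a $Y\in\fl$, inducing $\eta(y)=b+Ay$, such that
\begin{equation}\label{growth}
\|e^{\theta A}u\|\lesssim e^{\theta+|\theta|/10}\|u\|\qquad(u\in C',\ \theta\in\RR).
\end{equation}
Moreover, $e^{\theta\eta}(0)$ converges to a zero $p$ of $\eta$ as $\theta\to-\infty$.
\end{lemma}

\begin{proof}
Put $z_s=\exp(ise_0)o$ and $\|v\|_s=s\|v\|_{z_s}$ for $v\in E$ and $s\ge1$. By \eqref{harnack}, $\|v\|_\sigma\lesssim\|v\|_s$ for $\sigma\le s$. Let $s\to\infty$ along an ultrafilter on the integers. If $\|w_s\|_s\le1$, then the weak limit $w$ of $w_s$ in $E$ has $\|w\|_\sigma\lesssim1$ for every $\sigma$. Lemma \ref{ideal}(a) then gives $w\in V$ and $\|w\|_{e_0}\lesssim1$.

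Choose $Y_s\in\fl$ with $\|Y_s\|_{z_s}\lesssim1$ that induces $y\mapsto se_0+A_s(y-se_0)$. The operator $A_s$ is uniformly bounded for $\|\cdot\|_s$. So the weak limits $\bar Av=\lim A_sv$ define a bounded operator $\bar A$ on $(V,\|\cdot\|_{e_0})$.

For $w\in C$, flow from the point $sw\in D$ for a time $h\in[-1,1]$. Divide by $s$ and take the weak limit. Since $\bigcap_s\overline D/s=C$, we obtain
$$
w+h\bigl(e_0+\bar A(w-e_0)\bigr)+O(h^2)\in C,
$$
where the error is at most $Kh^2(1+\|w\|_{e_0})$ in $V$. Taking $w=0$ and both signs of $h$ gives $\bar Ae_0=e_0$. The same formula now shows that $(1+h\bar A)w$ is within $O(h^2\|w\|_{e_0})$ of $C$. So $e^{\theta\bar A}$ preserves $C$, and $e^{\theta(\bar A-1)}$ is a group of isometries of $V$.

Take the functional given by Lemma \ref{rank}(c), and average it under this group over a long interval. Then approximate it by the restriction of some $\varphi\in E^*$. Such restrictions are dense in $V^*$, because $V$ is reflexive. We obtain $\varphi(u)\ge\frac12\|u\|_{e_0}$ on $C$, with $\varphi\bar A-\varphi$ as small as we please in $V^*$.

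The functionals $\varphi A_s$ are bounded in $V^*$ and converge weakly to $\varphi\bar A$. By Mazur's theorem, some convex combination $Y$ of the $Y_s$ satisfies
$$|\varphi(Au)-\varphi(u)|\le\varphi(u)/10\qquad(u\in C).$$
Since $e^{\theta A}C=C$, integration gives \eqref{growth} for $u=e_0$. The general case follows from \eqref{dom} and Lemma \ref{cone}.

The vector $b$ is a linear combination of $e_0$ and finitely many $A_se_0$. For $\theta\le0$, the function $t\mapsto e^{\theta A}e^{tA_s}e_0$ is $O(e^{K|\theta|})$ on the complex disc $|t|\le1$. On $[-1,1]$ it is $O(e^{0.9\theta})$, by \eqref{growth}. By the two-constants theorem it is $O(e^{\theta/2})$ on a small fixed disc about $0$, and so is its derivative at $0$. Thus $e^{\theta A}b=O(e^{\theta/2})$, and $e^{\theta\eta}(0)=\int_0^\theta e^{tA}b\,dt$ converges.
\end{proof}

\subsection{The vertex}

We claim first that \emph{the weights of $\ad\eta$ on $\fa$ are at most $0.6$.} Suppose that the largest weight $\lambda$ exceeds $0.6$. The real part of an eigenvector gives $0\ne\xi\in\wh\fa$ with $e^{\theta\ad\eta}\xi=O(e^{\lambda\theta})$. Letting $\theta\to-\infty$ shows that a high power of the operator $\xi$ vanishes. So $e^{t\xi}(0)$ is a polynomial curve in $\wh D$.

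If this curve is not constant, then its degree $k$ is even, and its leading coefficient $u$ lies in $C'\setminus\{0\}$. As $\theta\to-\infty$,
$$
k!\,(0,e^{\theta A}u)=(e^{\theta\ad\eta}\xi)^k\bigl(1,e^{\theta\eta}(0)\bigr)=O(e^{1.2\theta}).
$$
But \eqref{growth}, applied to $e^{\theta A}u$, gives $\|e^{\theta A}u\|\gtrsim e^{1.1\theta}\|u\|$. Therefore $\xi(0)=0$. Now $\xi$ is a nilpotent linear field whose flow preserves the bounded neighborhood $\wh D\cap(-\wh D)$ of $0$. So $\xi=0$, and the claim follows.

Next we show that \emph{$3/4$ is not a weight of $A$ on $E$.} Otherwise there is a complex-valued functional $\psi\ne0$ on $\wh E$ with $\psi A=\mu\psi$ and $\Re\mu=3/4$. By \eqref{growth}, $\psi$ vanishes on the closed span $E'$ of $C'$. This space contains $E$, and hence $b$. It is invariant under the linear part $A_\xi$ of every $\xi\in\wh\fa$. Since $[\eta,\xi](0)=A\xi(0)-A_\xi b$, the nonzero functional $\xi\mapsto\psi(\xi(0))$ is an eigenfunctional of $\ad\eta$ with eigenvalue $\mu$. This contradicts the first claim.

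So $E$ splits into parts with weights above and below $3/4$. By \eqref{growth}, the dense subspace $V$ lies in the first part. Hence all weights of $A$ exceed $3/4$. The map $\xi\mapsto\xi(p)$ intertwines $\ad\eta$ with $A$, and therefore vanishes.

Thus $D-p$ is an open orbit of a \emph{linear} group. For $c$ near $1$ the orbit $c(D-p)$ meets it, and so equals it. Hence $D-p$ is an open convex cone, and it must be the interior of its recession cone $C$. It follows that $V=E$. Taking $e=-p$ proves Proposition \ref{vertex}. \qed

\subsection{The weights of the dilation}

Choose any $H_0\in\fg$ with $H_0(o)=ie(o)$. Proposition \ref{vertex} gives $[H_0,e]=e$. So $e^{\theta(\ad H_0-1)}$ is a bounded group on $V$. It also gives $\fl=V\oplus\fm$, where
$$\fm=\{Y:Y(o)=i[Y,e](o)\}$$
is the subalgebra of fields that fix the vertex $-ie$ of the tube. Note that $H_0\in\fm$. With $\Lambda_0=D(H_0-ie)(o)$ we have
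\begin{equation}\label{Lzero}
[H_0,Y](o)=\Lambda_0Y(o)+i[e,Y](o).
\end{equation}

\begin{proposition}\label{weights}
The weights of $\ad H_0$ lie in $\{0,\frac12,1\}$. Write $\fg=\fg^0\oplus\fg^{1/2}\oplus\fg^1$ accordingly. Then $\fm\subset\fg^0$, and
$$T_0=\{Y(o):Y\in\fg^0,\ [Y,e]=0\}$$
is the spectral subspace of $\Lambda_0$ of weight zero. In particular $T_0$ is complex.
\end{proposition}

\begin{proof}
Let $\fn_\lambda\subset\wh\fg$ be spanned by the real and imaginary parts of the eigenvectors of $\ad H_0$ whose eigenvalues have real part $\lambda$. Then $[\fn_\lambda,\fn_\mu]\subset\fn_{\lambda+\mu}$.

Let $0\ne Y\in\fn_\lambda$ with $\lambda\ne0$. Then $Y$ is nilpotent, so $Y(o)\ne0$. Comparing growth rates shows that $Y$ commutes with $\wh V$. Hence $Y\notin\wh\fm$. Thus the boundary of the spectrum on $\fm$ is imaginary, and so is the whole spectrum on $\fm$. The weights on $\fl$ are therefore $0$ and $1$.

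Suppose also that $\lambda\ne1$. By \eqref{Lzero}, $\ad H_0$ acts complex-linearly on $\fg/\fl=T_oM/V_\CC(o)$. Eigenvectors of weight $\lambda$ lift from this quotient, because $\lambda$ is not a weight on $\fl$. So there is $Y'\in\fn_\lambda$ with $Y'(o)-iY(o)\in\wh V_\CC(o)$. Under $e^{\theta\Lambda_0}$ this difference is $O(e^{\lambda\theta})$ for all $\theta$, whereas $\wh V_\CC(o)$ has weight $1$. So $Y'(o)=iY(o)$. By Lemma \ref{basic}(a),
$$0\ne[Y,Y']\in\fn_{2\lambda}.$$

The weights are bounded, so repeated doubling must reach $1$. Hence $\lambda$ is one of $\frac12,\frac14,\frac18,\dots$. In particular $\fn_{3/4}=0$. Suppose that $\lambda=\frac14$. Then $Z=[Y,Y']$ is a nonzero element of $\fn_{1/2}$, with a partner $Z'\in\fn_{1/2}$ as above. But $[Y,Z']=[Y',Z']=0$, so Jacobi's identity gives $[Z,Z']=0$. This is a contradiction. It also excludes all smaller $\lambda$, by doubling. So the boundary of the spectrum lies on three vertical lines, and hence so does the spectrum.

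By \eqref{Lzero}, the surjection $Y\mapsto(Y+i[e,Y])(o)$ from $\fg_\CC$ to $T_oM$ intertwines $\ad H_0$ with $\Lambda_0$. So $T_oM$ splits according to the same weights. The spaces $\fg^{1/2}$ and $\fg^1$ commute with $e$, so their values have weights $\frac12$ and $1$. The values of $\fm$ lie in $iV(o)$ and have weight $1$. Finally $[\fm,e]=V$, so $\fg^0$ is the sum of $\fm$ and the centralizer of $e$ in $\fg^0$. Since $\fg(o)=T_oM$, the subspace of weight zero is $T_0$.
\end{proof}

If $\ell=0$, we put $V=0$, $e=H_0=0$ and $\fg^0=\fg$, so that $T_0=T_oM$.

\section{The Grading}

\subsection{Placing the triples}

Let $\fs_1,\dots,\fs_k$ be the maximal family of Section \ref{maximal}, and let $\fc$ be its centralizer. By Lemma \ref{dichotomy}(a), every $\fs_j$ commutes with $V$.

The map $\exp(4\pi R_j)$ acts trivially on $\fg$. So it commutes with $G$ and has constant displacement. By Lemma \ref{basic}(d), $f(\exp(tR_j)z)$ has period $4\pi$ for every bounded holomorphic $f$. The speed of $\exp(isR_j)z$ therefore decays exponentially, and this curve converges to a zero of $R_j$. Doing this for $j=1,\dots,k$ in turn gives a common zero. After conjugating the triples, we may assume that $R_j(o)=0$ for all $j$.

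Put $N_j=\ad X_j$. If $[H_j,L]=-\kappa L$ with $\kappa\in\{\frac12,1\}$, a computation in $\mathfrak{sl}_2$ gives
\begin{equation}\label{lowest}
[R_j,e^{iN_j}L]=-i\kappa\,e^{iN_j}L .
\end{equation}
Since $R_j$ is positive, $-i\kappa$ is not an eigenvalue of $DR_j(o)$. So every eigenvector of $\ad R_j$ with this eigenvalue vanishes at $o$. Taking $L=X_j^-$ gives $H_j(o)=iX_j(o)$.

Suppose that $Y(o)$ is annihilated by all $DR_j(o)$. Average $Y$ over the flows of the $R_j$, and subtract multiples of the $R_j$. This gives an element of $\fc$ with the same value at $o$. In particular, we choose $H_0$ in $\fc$. Then $\fs_j\subset\fg^0$ for all $j$.

\begin{lemma}\label{nozero}
Every element of $\fb=\{Y\in\fc\cap\fg^0:[Y,e]=0\}$ vanishes at $o$.
\end{lemma}

\begin{proof}
By averaging, $\fb(o)$ is the common kernel of the $DR_j(o)$ in $T_0$. So it is a complex subspace. If it is nonzero, Proposition \ref{scaling} gives a translation $X'\in\wh\fb$. Choose a minimal translation $X''\le X'$ in $\wh\fg$.

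The flows of $X_j$ and $X_j^-$ fix $X'$. They move $X''$ polynomially within an order interval, so $X''$ commutes with every $\fs_j$. Also $e^{\theta\ad H_0}X''\le e^{\theta\ad H_0}X'$, so $X''$ has weight zero for $H_0$.

If $X''$ were a sandwich, it would be dominated by a multiple of $e$, and so would have weight one. Hence it is not a sandwich. By Lemma \ref{dichotomy}(b) it belongs to a new triple that commutes with all the $\fs_j$. This contradicts the maximality of $k$.
\end{proof}

\subsection{The total grading}

Put
$$X=e+\sum_{j=1}^kX_j,\qquad H=H_0+\sum_{j=1}^kH_j,\qquad N=\ad X.$$
Then $X$ is a translation, $[H,X]=X$ and $H(o)=iX(o)$. It follows that $\exp(\theta H)o=\exp(i(e^\theta-1)X)o$.

The commuting operators $\ad H_j$ grade $\fg$ by multi-weights $(\kappa_0,\dots,\kappa_k)$. These are half-integers, with $\kappa_0\ge0$, and the weight for $H$ is their sum. An element $Y$ of positive weight is nilpotent. By \eqref{harnack},
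$$\|e^{-\theta\ad H}Y\|_o=\|Y\|_{\exp(\theta H)o}\gtrsim e^{-\theta}\|Y\|_o\qquad(\theta\ge0),$$
so its weight is at most $1$. For $j\ge1$, the map $e^{\pi\ad R_j}$ changes the sign of $\kappa_j$ and keeps the other entries. Therefore
\begin{equation}\label{bound}
\kappa_0+|\kappa_1|+\dots+|\kappa_k|\le1 .
\end{equation}
Write $\fg=\fg_{-1}\oplus\fg_{-1/2}\oplus\fg_0\oplus\fg_{1/2}\oplus\fg_1$ for the grading by $H$.

\begin{proposition}\label{graded}
Evaluation at $o$ maps $\fg_{1/2}\oplus(\fg_1)_\CC$ bijectively onto $T_oM$. It also maps $\fg_0\oplus\fg_{1/2}\oplus\fg_1$ onto $T_oM$.
\end{proposition}

\begin{proof}
Put $Y^\flat=(e^{iN}Y)(o)$. Since $e^{iN}H=H-iX$, this map intertwines $\ad H$ with $\Lambda=D(H-iX)(o)$.

\emph{Step 1: $Y^\flat=0$ if $Y$ has weight at most zero.} We may assume that $Y$ has a single multi-weight. If some $\kappa_j<0$, use \eqref{lowest}; the other factors of $e^{iN}$ commute with $R_j$.

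Otherwise all $\kappa_j$ vanish. Then $Y$ is a combination of $H_1,\dots,H_k$ and an element $Y_1\in\fc\cap\fg^0$, and we have $H_j^\flat=0$. Choose $Y_2\in\fc$ with $Y_2(o)=i[Y_1,e](o)$. By Proposition \ref{vertex}, $Y_2\in\fm$ and $[Y_2,e]=[Y_1,e]$. So $Y_2^\flat=0$ and $Y_1-Y_2\in\fb$. Lemma \ref{nozero} gives $Y_1^\flat=0$.

\emph{Step 2: the tangent space.} By Step 1, $T_oM=T_{1/2}\oplus T_1$, where $T_\kappa=(\fg_\kappa)_\CC(o)$ has weight $\kappa$ for $\Lambda$. Expanding $Y^\flat=0$ gives
\begin{align*}
Y(o)&=i[Y,X](o)&&\text{for }Y\in\fg_0\oplus\fg_{-1/2},\\
Y(o)&=-\tfrac12(N^2Y)(o)&&\text{for }Y\in\fg_{-1}.
\end{align*}
By Lemma \ref{basic}(a),(b), evaluation is injective on $\fg_{1/2}$ and on the abelian algebra $(\fg_1)_\CC$. Since $\fg(o)=T_oM$, we conclude that
$$\fg_0(o)=i\fg_1(o),\qquad T_{1/2}=\fg_{1/2}(o)+\fg_{-1/2}(o).$$
It remains to show that $\fg_{-1/2}(o)\subset\fg_{1/2}(o)$.

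\emph{Step 3: elements of weight $-\frac12$.} By \eqref{bound}, it suffices to treat an element $L$ with $\kappa_j=-\frac12$ for one $j\ge1$ and all other entries zero. Put
$$Y=[L,X]=[L,X_j],\qquad\xi=Y(o),\qquad m=[L,Y],\qquad L_1=[L,m].$$
Then $L(o)=i\xi$, and we may assume that $\xi\ne0$. Also $[L,L_1]=qX_j^-$ for some real $q$. The element $m$ has multi-weight zero and commutes with $X$ and $X_j$. So it commutes with $\fs_j$, and $m(o)=0$ by Step 2. We have
\begin{equation}\label{quartic}
e^{t\ad L}X_j=X_j+tY+\tfrac12t^2m+\tfrac16t^3L_1+\tfrac1{24}qt^4X_j^-\in W .
\end{equation}

Hence $q\ge0$. If $q=0$, then $L_1=0$, and $m$ is a limit of multiples of conjugates of $X_j$. So $m$ is nilpotent, and $m=0$ because $m(o)=0$. Lemma \ref{basic}(a) then gives $\xi=0$. Therefore $q>0$.

Apply $N_j$ to $[L,L_1]=qX_j^-$. Using $N_jL=-Y$, $N_jm=0$ and $[L,[Y,m]]=[Y,L_1]$, we find $[Y,L_1]=qH_j$. Since $[X_j^-,Y]=L$,
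$$[m,L_1]=[L,[Y,L_1]]-[Y,[L,L_1]]=\tfrac32qL .$$
This is a familiar identity for Freudenthal triple systems. Put $\rho=(3q/2)^{1/2}$ and $B=Dm(o)$. Then $(\ad m)^2L=-\rho^2L$, and applying $N_j$ gives $B^2\xi=-\rho^2\xi$. Moreover $DR_j(o)\xi=\frac12L(o)=\frac i2\xi$.

Average \eqref{quartic} over the flow of $R_j$. The result is the positive field
$$\bigl(1+\tfrac1{36}\rho^2t^4\bigr)R_j+\tfrac12t^2m,$$
which vanishes at $o$. If $B\xi-i\rho\xi$ were nonzero, it would be an eigenvector of the derivative of this field at $o$, with eigenvalue
$$\tfrac i2\bigl(1+\tfrac1{36}\rho^2t^4-\rho t^2\bigr).$$
For $\rho t^2=6$ this equals $-2i$, which is impossible for a positive field. Hence $B\xi=i\rho\xi$, and
$$L(o)=i\xi=\rho^{-1}[m,Y](o)\in\fg_{1/2}(o).\qedhere$$
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Descent to the original domain}

Call $H\in\fg$ \emph{admissible} if it has two properties.
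\begin{itemize}
\item Every weight of $\ad H$ is at distance less than $1/10$ from $\{0,\pm\frac12,\pm1\}$.
\item The corresponding five spectral subspaces $\fg_\kappa$ satisfy the conclusions of Proposition \ref{graded}.
\end{itemize}
Growth estimates show that $[\fg_\kappa,\fg_\lambda]\subset\fg_{\kappa+\lambda}$ for such an $H$.

Suppose that a sequence $(H_n)$ represents an admissible element of $\wh\fg$. An ultraproduct of operators is invertible, or surjective, only if almost all of its factors are. So the spectral condition holds for almost all $n$, and the spectral projections of the limit are the limits of those of $\ad H_n$. The two conditions on evaluation then hold for almost all $n$ as well. Thus some $H_n$ is admissible.

The maximal model has an admissible element, and it was reached by finitely many ultrapowers. Hence the original algebra $\fg=\mathfrak{aut}(\Omega)$ has an admissible element $H$. From now on we work on $\Omega$ itself.

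\subsection{Siegel coordinates}

Put $V=\fg_1$ and $\fn=\fg_{1/2}\oplus V$. Then $[\fn,\fn]\subset V$ and $[\fn,V]=0$. Also $T_o\Omega=\fn(o)\oplus iV(o)$. So $U=\fn(o)\cap i\fn(o)$ is a closed complex subspace complementary to $V_\CC(o)$. For $b\in U$, let $Y_b\in\fn$ be the field with value $b$ at $o$.

The fields $\bar Z_b=(Y_b+iY_{ib})/2$ vanish at $o$. Their brackets lie in $V_\CC$ and vanish at $o$, so they are zero. Therefore the conjugate fields $Z_b$ also commute, and
$$[Y_b,Y_c]=4\Im\Phi(b,c)$$
for a bounded Hermitian map $\Phi:U\times U\to V_\CC$. In the chart $(u,w)\mapsto\exp(Z_u+w)o$, the elements of $V$ are the real translations in $w$, and
$$Z_b=(b,0),\qquad\bar Z_b=(0,2i\Phi(u,b)).$$

Let $Y\in\fg_0$. Its brackets with $V$ show that it has the form $(\alpha(u),[Y,w]+\beta(u))$. Its bracket with $Y_b$ lies in $\fn$. The first component of this relation shows that $D\alpha$ is constant. The part of the second component that is complex-linear in $b$ shows that $D\beta$ is constant. Thus $\fg_0\oplus\fn$ acts by affine fields.

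Let $\cD\subset U\times V_\CC$ be the orbit of the origin under the flows of these fields. The algebra $\fg_0\oplus\fn$ is transitive on both $\Omega$ and $\cD$. So the chart and its inverse continue equivariantly along all paths. This gives a covering map from the universal cover $\widetilde\Omega$ onto $\cD$.

The orbits of $\fn$ are the level sets of $y=\Im w-\Phi(u,u)$. An element $Y\in\fg_0$ acts on the variable $y\in V$ as an affine field with linear part $\ad Y$. The field $H$ has a unique zero $y_0$ there. The map $Y\mapsto Y(y_0)$ intertwines $\ad H|_{\fg_0}$ with $\ad H|_V$, so it vanishes. Move the origin to $y_0$. Then
$$\cD=\{\Im w-\Phi(u,u)\in C_0\},$$
where $C_0$ is the open orbit of a vector $x\in V$ under the linear group generated by $e^{\ad\fg_0}$. As in Section 6.3, $C_0$ is invariant under multiplication by positive scalars.

The ray $(0,isx)$, $s\ge1$, lies in $\cD$. It lifts to a complete forward trajectory of $ix$ in $\Omega$. By Lemma \ref{halfplane}(a), $x$ is positive. Put $C=W\cap V$. Then $C_0\subset\intr C$. Also $C_0+C\subset C_0$, since the flows of $iC$ exist on $\widetilde\Omega$. As $\epsilon x\in C_0$ for all $\epsilon>0$, it follows that $C_0=\intr C$. So $\cD$ is contractible, and $\widetilde\Omega\cong\cD$.

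Here $V\ne0$, since otherwise $\Omega$ would contain an entire curve. The norm of $V$ is equivalent to $\|\cdot\|_x$. By Lemmas \ref{ideal}(b) and \ref{rank}, $V$ is isomorphic to a Hilbert space, and $C$ has finite rank and a bounded base.

Suppose that $\Phi(b,b)\notin C$. Then $y=\Phi(b,b)+tx\in\partial C$ for some $t>0$. For $\epsilon>0$, the discs
$$\zeta\mapsto(\zeta b,\ i(y+\epsilon x)),\qquad|\zeta|\le1,$$
lie in $\cD$, and their boundaries stay in a compact set as $\epsilon\to0$. By the maximum principle, the Carath\'eodory norm of the field $x$ is bounded at their centers. So the path of centers has finite length in $\Omega$, and it converges in $\widetilde\Omega\cong\cD$. But its limit $(0,iy)$ is not in $\cD$. Hence $\Phi(b,b)\in C$.

The disc $\zeta\mapsto(\zeta b,ix)$ lies in $\cD$ for $|\zeta|^2\|\Phi(b,b)\|<c$. The Schwarz lemma gives $\|b\|^2\lesssim\|\Phi(b,b)\|$. Thus $\cD=\cD(C,\Phi)$ is an affinely homogeneous Siegel domain.

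A deck transformation of $\cD\to\Omega$ commutes with $\fn_\CC$ and $H$. The field $\bar Z_b-v$, with $v\in V_\CC$, vanishes exactly where $2i\Phi(u,b)=v$. So the transformation preserves $u$. Since it commutes with the $Z_b$ and with $V_\CC$, it is a translation by some $w_0\in V_\CC$. Then $[H,w_0]=0$, so $w_0=0$. Therefore $\Omega\cong\cD(C,\Phi)$.

\subsection{The converse and the corollary}

Let $\cD(C,\Phi)$ be a Siegel domain, with $\varphi(v)\ge\|v\|$ on $C$. Then $C$ lies in the Lorentz cone $\{\|v\|\le2\varphi(v)\}$. A Cayley transform $\chi$ maps the tube over the interior of that cone onto a bounded domain in $V_\CC$ [KU]. On $\cD(C,\Phi)$ we have $\|u\|^2\lesssim\Im\varphi(w)$. So
$$(u,w)\mapsto\Bigl(\frac u{\varphi(w)+i},\ \chi(w)\Bigr)$$
is a biholomorphism onto a bounded domain. That domain is Lie homogeneous if $\cD(C,\Phi)$ is affinely homogeneous. This completes the proof of Theorem \ref{main}. \qed

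\begin{proof}[Proof of Corollary \ref{ball}]
Siegel domains are convex. If $\dim V=1$, then $\cD(C,\Phi)$ is the Cayley transform of a Hilbert ball, whose Carath\'eodory norm is Hilbertian.

Let $\dim V\ge2$ and $x\in\intr C$. We claim that the Carath\'eodory norm of $v\in V$ at $(0,ix)$ is $\frac12\|v\|_x$. Positive functionals give the lower bound. If $-x\le v\le x$, the upper bound comes from the disc
$$w=\tfrac12h(\zeta)(x+v)+\tfrac12h(-\zeta)(x-v),\qquad h(\zeta)=i\,\frac{1+\zeta}{1-\zeta}.$$
Choose $v\in\partial C$ with $\|v\|_x=1$. The whole segment from $v$ to $x$ has order norm $1$. So the Carath\'eodory norm is not strictly convex at this point, and by homogeneity it is not strictly convex anywhere.
\end{proof}

\section{Concluding Remarks}

Homogeneity has been understood throughout in the Lie sense. In infinite dimensions, transitivity of the abstract automorphism group is a formally weaker hypothesis, and our theorem says nothing about it.

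Theorem \ref{main} reduces the classification of Lie homogeneous bounded domains to that of the linear data $(C,\Phi)$. We have not carried out this further classification. In finite dimensions it is the theory of normal $j$-algebras [PS].

The geometry of Hilbert space enters the proof through reflexivity and through the rank bound of Lemma \ref{rank}. That bound fails for the unit ball of $\ell^\infty$. For homogeneous domains in such Banach spaces a different approach will be needed.

\end{document}
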